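\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{reduction}[theorem]{Reduction}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fit}{\mathbf{F}}
\newcommand{\Op}{\mathbf{O}}
\begin{document}
\title[Isomorphisms of abelian Cayley digraphs]
{The isomorphism problem for Cayley digraphs of abelian groups without small prime divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

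\begin{abstract}
Two Cayley digraphs $\Cay(A,S)$ and $\Cay(B,T)$ can be isomorphic although no group isomorphism maps $S$ to $T$. For cyclic groups, the missing isomorphisms were found by Klin, P\"oschel and Muzychuk.

We find them for all abelian groups of order $p^n$ with $p>(2n)^{25}$, and for all abelian groups whose prime divisors are large compared with the largest multiplicity. Isomorphic Cayley digraphs of two such groups are always related by a map $x\mapsto\sum_i\lfloor\xi_i(x)\rfloor z_i$, where the $\xi_i$ are rational linear forms, subject to an explicit condition on $S$ and $T$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $A$ be a finite abelian group, written additively, and let $S\subseteq A$. The arcs of the \textit{Cayley digraph} $\Cay(A,S)$ are the pairs $(x,x+s)$ with $x\in A$ and $s\in S$. The isomorphism problem asks when $\Cay(A,S)\cong\Cay(B,T)$. The answer one hopes for is a \textit{solving set}: an explicit family of bijections $A\to B$ that contains an isomorphism whenever there is one. A group is a DCI-\textit{group} if its automorphisms form a solving set for its Cayley digraphs.

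The letters $p$ and $q$ are reserved for primes, and $A_p$ is the Sylow $p$-subgroup of $A$.

Most work on the problem concerns DCI-groups. Dobson, Morris and Spiga~\cite{DMS} established this property for the dihedral groups of order $6p$ with $p\geq5$, and Kov\'acs and Somlai~\cite{KS} for all dihedral groups of square-free order. The groups $C_p^5$ and $C_p^2\times C_q^2$ are DCI-groups~\cite{FK,KMPRS}, whereas $C_p^{2p+3}$ is not~\cite{Somlai}. P\'alfy~\cite[Problem~1]{Palfy} asks whether the rank of an elementary abelian DCI-group is bounded.

However, DCI-groups are rare: an element of order $p^2$, with $p$ odd, already destroys the property. Outside this class, the principal result is the solution for cyclic groups, begun by Klin and P\"oschel~\cite{KP} and completed by Muzychuk~\cite{Muz}. Its solving sets consist of \textit{generalised multipliers}, which multiply the $p$-adic digits of a number by possibly different units. For non-cyclic groups we know only of partial results. These include an algorithm for $C_p\times C_{p^k}$ with $p\leq3$~\cite{Ryabov}, a study of the circulants that are Cayley digraphs of a second abelian group~\cite{DM}, and a reduction to Sylow subgroups for cube-free orders~\cite{WQYG}.

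Our starting point is that a digit can be written as $\lfloor x/p^i\rfloor-p\lfloor x/p^{i+1}\rfloor$, and that such expressions make sense for every abelian group. Let $\pi:\Z^d\to A$ be an epimorphism, let $\xi_1,\ldots,\xi_k:\Z^d\to\Q$ be linear forms and let $z_1,\ldots,z_k\in B$. Suppose that, for $u\in\ker\pi$, each $\xi_i(u)$ is an integer and $\sum_i\xi_i(u)z_i=0$. For $s=\pi(u)$ we may then set
$$\psi(s):=\sum_{i=1}^k\lfloor\xi_i(u)\rfloor z_i\quad\textrm{and}\quad L_\psi(s):=\langle z_i\mid\xi_i(u)\notin\Z\rangle.$$
We call $\psi:A\to B$, together with this presentation, a \textit{carry map}. For $x,s\in A$ we have
\begin{equation}\label{eq:carry}
\psi(x+s)-\psi(x)\in\psi(s)+L_\psi(s).
\end{equation}
Put $p_0(n):=\max\{(2n)^{25},(8n)^{2^n}\}$.

\begin{theorem}\label{thrm:main}
Let $n\geq1$ and let $A$ and $B$ be abelian groups of the same order. Assume that either
\begin{enumerate}
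\item[(i)] $|A|=p^n$ with $p>(2n)^{25}$, or
\item[(ii)] every prime divisor $p$ of $|A|$ satisfies $p>p_0(n)$ and $p^{n+1}\nmid|A|$.
\end{enumerate}
Then $\Cay(A,S)\cong\Cay(B,T)$ if and only if there is a bijective carry map $\psi:A\to B$ with $\psi(S)=T$ and $\psi(s)+L_\psi(s)\subseteq T$ for every $s\in S$. Moreover, $\psi$ can be chosen to be a direct product of carry maps $A_p\to B_p$.
\end{theorem}

The groups $A$ and $B$ need not be isomorphic, and only their order is restricted. We record two consequences.

\begin{corollary}\label{cor:wreath}
Let $A$ and $B$ be as in Theorem~\ref{thrm:main}, with $\Cay(A,S)\cong\Cay(B,T)$. Then either a group isomorphism maps $S$ to $T$, or there are subgroups $0<Y\leq U<A$ such that $S\setminus U$ is a union of $Y$-cosets.
\end{corollary}

\begin{corollary}\label{cor:dci}
For each $n$ there is a number $p_1(n)$ such that every direct product of groups $C_p^{d_p}$, over distinct primes $p>p_1(n)$ and with $d_p\leq n$, is a $\mathrm{DCI}$-group.
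\end{corollary}

In particular, the rank in P\'alfy's question is unbounded. Theorem~\ref{thrm:main} says nothing about small primes, so it does not contain Muzychuk's theorem, and we have not tried to optimise the bounds. The classification of finite simple groups is used for~(ii) only.

Section~\ref{basic} collects some tools, and Section~\ref{reductions} sets up the proof, which has four steps. In Sections~\ref{stepI} and~\ref{stepII} we show that a suitable isomorphism is polynomial of small degree on many sections of $A$. In Section~\ref{stepIII} we construct a carry map having the same linear part on all these sections. Section~\ref{stepIV} puts the pieces together.

\section{Some basic results}\label{basic}
Maps are written on the left. The $2$-\textit{closure} $G^{(2)}$ of $G\leq\Sym(\Omega)$ consists of the permutations preserving each orbital of $G$, that is, each $G$-orbit on $\Omega^2$. Automorphism groups of digraphs are $2$-closed. If $G$ is a $p$-group, or has odd order, then the same holds for $G^{(2)}$, see~\cite{Wielandt}. If $G$ contains a regular abelian group $A$, then every block system of $G$ consists of the orbits of a subgroup of $A$.

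Once a base point is chosen, we may identify $\Omega$ with $A$. For an integer $h$ coprime to $|A|$, we write $h_A$ for the \textit{power map} $x\mapsto hx$. We call $(-1)_A$ the \textit{inversion} about the base point. The next lemma is Schur's multiplier theorem.

\begin{lemma}\label{schur}
Let $A$ and $B$ be regular abelian subgroups of a $2$-closed group $G$. Then $h_A$ permutes the orbitals of $G$ and normalises $G$, and $h_A^{-1}h_B\in G$.
\end{lemma}
\begin{proof}
We may suppose that $h$ is prime. The adjacency matrix of $\Cay(A,hO)$ is congruent modulo $h$ to the $h$th power of that of $\Cay(A,O)$. So $h_A$ maps each orbital to a union of orbitals, which does not depend on $A$. By counting, this union is a single orbital.
\end{proof}

\begin{lemma}\label{affine}
Let $V$ be a vector space of odd order and let $E$ be a regular abelian subgroup of $\AGL(V)$ whose inversion $\iota$ about $0$ lies in $\AGL(V)$. Then $\iota$ is the scalar $-1$ and $E$ is the translation group.
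\end{lemma}
\begin{proof}
The linear involution $\iota$ fixes only $0$, so $\iota=-1$. Hence $E=[E,\iota]$ consists of translations.
\end{proof}

For a map $f:A\to B$, put $\Delta_sf(x):=f(x+s)-f(x)$. We say that $f$ has \textit{degree} at most $D$ if every product of $D+1$ operators $\Delta_s$ kills $f$. When $B$ is a $p$-group, a map of finite degree is constant on the cosets of the Hall subgroup $A_{p'}$. If also $D<p$, then $f$ is uniquely a sum $f_0+\cdots+f_D$ of \textit{homogeneous} maps, where $f_j$ is the diagonal of a symmetric $j$-additive map. Such maps can be composed and differentiated by the usual rules, as long as all degrees stay below $p$.

Let $p$ be odd and let $\mu$ be the group of $(p-1)$th roots of unity in the ring $\Z_p$ of $p$-adic integers. It acts on a finite abelian group by multiplying the $p$-component, and on maps by $f\mapsto h^{-1}fh$. For a map $f$ between abelian $p$-groups, set
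$$\partial f(s):=\frac1{p-1}\sum_{h\in\mu}h^{-1}f(hs).$$
When $f$ has degree less than $p$, this is its linear part $f_1$.

An element of a $\Z_p\mu$-module has \textit{weight} $j\in\Z/(p-1)$ if each $h\in\mu$ multiplies it by $h^j$. The \textit{weights} of a finite $p$-group on which $\mu$ acts are the weights occurring in its abelian $\mu$-invariant sections. Thus a homogeneous map of degree $j$ has weight $j-1$, and translations have weight $-1$.

Finally, let $U$ be a finitely generated $\Z_p$-module. In the completed group ring $\Z_p[[U]]$, put
$$y(u):=\frac1{p-1}\sum_{h\in\mu}h^{-1}[hu].$$
This element has weight $1$. It is congruent to $[u]-1$ modulo $([u]-1)^2$, and so is a unit multiple of $[u]-1$.

\section{Notation and preliminary reductions}\label{reductions}
The ``if'' part of Theorem~\ref{thrm:main} follows from~\eqref{eq:carry}. For the converse we follow Babai~\cite{Babai}, and regard $A$ and $B$ as regular groups of automorphisms of one digraph $\Gamma$ with vertex set $\Omega$. A base point $\omega$ determines a bijection $\varphi:A\to B$ by the rule $a(\omega)=\varphi(a)(\omega)$. This is an isomorphism from $\Cay(A,S)$ to $\Cay(B,T)$, and it remains one if the action of $B$ is conjugated by an element of $\Aut(\Gamma)$.

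The following lemma is modelled on Muzychuk's theorem for cyclic groups~\cite{Muz1}; see also~\cite[Section~3]{KS}.

\begin{lemma}\label{soluble}
Let $A$ and $B$ be regular abelian subgroups, of order coprime to $6$, of a $2$-closed group $X$. Then $\langle A,B^x\rangle$ is soluble for some $x\in X$.
\end{lemma}
\begin{proof}
Put $\tilde A:=A\langle(-1)_A\rangle$ and $\tilde B:=B\langle(-1)_B\rangle$. By Lemma~\ref{schur}, both lie in the group $\tilde BX$. Replace $\tilde B$ by an $X$-conjugate for which $G:=\langle\tilde A,\tilde B\rangle$ is as small as possible. Then $G$ has no non-trivial transitive action in which $\tilde A$ and $\tilde B$ each fix a point.

Suppose that $G$ is insoluble. We shall find a non-abelian chief factor $N/M$, and in each of its simple factors $F$ a conjugacy class $\mathcal C_F$ of non-trivial proper subgroups, with two properties. First, the classes correspond under all isomorphisms between factors. Second, the stabiliser of $F$ in $\tilde A$ normalises a member of $\mathcal C_F$, and likewise for $\tilde B$. Then $G$ is transitive on $\prod_F\mathcal C_F$, while $\tilde A$ and $\tilde B$ have fixed points, a contradiction.

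Take a maximal chain of block systems $\mathcal B_0,\mathcal B_1,\ldots$, starting from the singletons, with kernels $G_0,G_1,\ldots$. Choose $i$ with $G_i/G_{i-1}$ insoluble. For $\Theta\in\mathcal B_i$, let $G^\Theta$ be the primitive group induced by the stabiliser of $\Theta$ on the blocks of $\mathcal B_{i-1}$ inside $\Theta$. The group $Y:=A\cap G_i$ induces a regular abelian subgroup of $G^\Theta$.

Suppose that $G^\Theta$ is affine. Let $R_\Theta$ consist of the elements of $G_i$ inducing translations in $G^\Theta$, and put $R:=\bigcap_\Theta R_\Theta$. As $R/G_{i-1}$ is abelian, there is a non-abelian chief factor $N/M$ with $R\leq M<N\leq G_i$. Let $F$ be a simple factor. If all the normal subgroups $N\cap R_\Theta$ of $N$ projected onto $F$, then so would their iterated commutator, which lies in $R$. Hence some $N\cap R_\Theta$ projects trivially. Let $\iota\in\tilde A$ be the inversion about a point of $\Theta$. By Lemma~\ref{affine}, $[N,\iota]\leq N\cap R_\Theta$, so $\iota$ normalises and centralises $F$. The stabiliser of $F$ in $\tilde A$ is $A_1\langle\iota\rangle$ for some $A_1\leq A$, and it centralises $F$ because $A_1=[A_1,\iota]$. The same applies to $\tilde B$, and we take the Sylow $2$-subgroups for $\mathcal C_F$.

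Suppose that $G^\Theta$ is not affine. By Li's classification of the primitive groups with a regular abelian subgroup~\cite[Theorem~1.1]{Li}, its socle is $F^l$ in product action, with $F$ simple of some degree $k$. Moreover, a regular abelian subgroup normalises each factor and induces a regular group $E$ on the corresponding $k$ points. As $\gcd(k,6)=1$, the classification leaves three possibilities: $k$ is prime; or $F=\PSL_d(r)$ and $E$ is a Singer cycle; or $F=\Alt(k)$ with $k$ composite. Let $\mathcal C_F$ consist, respectively, of the Sylow $k$-subgroups, of the intersections of $F$ with Singer cycles, or of the stabilisers of the partitions into $q$-sets, where $q$ is the least prime dividing $k$.

Take $M=G_{i-1}$ and any chief factor $N/M$ with $N\leq G_i$. Then $N$ induces the socle of every $G^\Theta$, so each simple factor $F$ of $N/M$ is identified with a factor of one of these socles. The image of $Y$ in $\Aut(F)$ is $E$. The stabiliser of $F$ in $\tilde A$ normalises every subgroup of $E$, and hence a member of $\mathcal C_F$; in the last case, use the orbits of a subgroup of order $q$. Again the same applies to $\tilde B$.
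\end{proof}

Sylow's theorem in case~(i), and Lemma~\ref{soluble} with Hall's theorem in case~(ii), now give the following.

\begin{reduction}\label{reduction1}
{\rm We may assume that $A$ and $B$ lie in a subgroup $K$ of $\Aut(\Gamma)$ satisfying
\begin{itemize}
\item[$(*)$] no $p^{n+1}$ divides $|\Omega|$, and either $K$ is a $p$-group with $p>(2n)^{25}$, or every prime divisor of $|K|$ exceeds $p_0(n)$.
\end{itemize}}
\end{reduction}

Call a digraph \textit{reduced} if it is connected and distinct vertices have distinct out-neighbourhoods. Set $m:=6n^5$. The next two sections prove the following statement.

\begin{proposition}\label{rigid}
Let $K\leq\Sym(\Omega)$ satisfy $(*)$, contain the regular abelian groups $A$ and $B$, and have a reduced orbital digraph. Then $\varphi$ is a direct product of maps $\varphi_p:A_p\to B_p$, and $\Delta_u^m\varphi_p=0$ for $u\in A_p$. Moreover, for $s\in A$ with components $s_p$, the elements $\sum_p\partial\varphi_p(s_p)$ and $\varphi(s)$ of $B$ lie in the same $K_\omega$-orbit.
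\end{proposition}

\section{Step I: $A$ lies in the Fitting subgroup}\label{stepI}
Assume the hypotheses of Proposition~\ref{rigid}, and identify $\Omega$ with $A$ so that $\omega=0$. There is a $K_\omega$-orbit $O$ with $\langle O\rangle=A$ and $O+z\neq O$ for all $z\neq0$. The group $G:=K^{(2)}$ has odd order, and so is soluble by the Feit--Thompson theorem. It is normalised by the group $H$ of power maps of $A$.

Fix a maximal chain of blocks $0=Y_0<\cdots<Y_r=A$ of $G$, and let $G_i$ be the kernel of $G$ on $A/Y_i$. Each $Y_i/Y_{i-1}$ carries a soluble primitive group. By Lemma~\ref{affine}, $Y_i/Y_{i-1}$ is elementary abelian and induces the translations of this group. The same holds on every coset of $Y_i$.

\begin{lemma}\label{cut}
If $U<A$, then $|O\setminus U|\geq|O|/(4n)$.
\end{lemma}
\begin{proof}
We may suppose that $U$ has prime index $q$. For $a\in A$, let $\delta(a)$ be the probability that $g(a)-g(0)\notin U$ for a random $g\in G$. This is the proportion of the $G_\omega$-orbit of $a$ lying outside $U$. We have $\delta(a+b)\leq\delta(a)+\delta(b)$, and $\delta$ is $H$-invariant by Lemma~\ref{schur}.

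Take the least $i$ with $Y_i\not\leq U$. Then $Y_i/Y_{i-1}$ is a $q$-group, $\delta$ vanishes on $Y_{i-1}$, and its average on $Y_i$ is $1-1/q$. So $\delta(a)\geq1/2$ for some $a\in A_q$. Now $a$ is a sum of at most $n$ multiples of $q$-components of elements $s\in O$. As $q$ is odd, each such multiple equals $h_1s+h_2s$ for some $h_1,h_2\in H$. Hence $1/2\leq2n\delta(s)$ for $s\in O$.
\end{proof}

\begin{lemma}\label{density}
Let $K_\omega$ act by automorphisms on a subgroup $W$ of $A_p$. Let $Z\leq W$ and $z\in W\setminus Z$. Then $g(z)\in Z$ with probability less than $1/(4n)$ for a random $g\in K_\omega$.
\end{lemma}
\begin{proof}
Call this probability $\varepsilon(Z)$. Suppose that $K$ is a $p$-group. Then $g^t(z)+Z$ is a polynomial in $t$ of degree less than $n$, and is non-zero at $t=0$. It vanishes for fewer than $n$ of the values $t=1,\ldots,p-1$. Each such $g^t$ is uniformly distributed, so $\varepsilon(Z)<n/(p-1)<1/(4n)$.

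In the other case write $|Z|=p^k$ and $p_0=p_0(n)$. We show by induction on $k$ that $\varepsilon(Z)<2p_0^{-1/2^k}$, which suffices. If $Z$ is invariant, then $\varepsilon(Z)=0$. Otherwise the stabiliser of $Z$ has index greater than $p_0$. As $\varepsilon(Z)^2$ is the average of $\varepsilon(Z\cap g(Z))$, it is at most $p_0^{-1}+2p_0^{-1/2^{k-1}}<4p_0^{-1/2^{k-1}}$.
\end{proof}

The second half of the next proof uses the $2$-closure to cut a permutation down to part of its support, as in~\cite[Lemma~2]{Dobson} and~\cite[Lemma~4.2]{DMS}.

\begin{lemma}\label{shear}
Suppose that $Y:=Y_i$ lies in the Fitting subgroup $\Fit(G_i)$, and let $P:=\Op_p(G_i)$. Then every element of $C:=\mathbf C_P(Y)$ has the form $x\mapsto x+f(x)$, where $f:A\to Y_p$ has degree less than $n$.
\end{lemma}
\begin{proof}
An element of $C$ acts on each $Y$-coset as a translation. We may thus regard $C$ as an additive group of maps $f:A\to Y_p$, constant on $Y$-cosets. It contains the constants and the centre $Z$ of $P$. If $f\in Z$, then the translation by $f(x)$ commutes with $P$ on $x+Y$, and hence everywhere, since $A$ normalises $P$. So each of $C$ and $Z$ is closed under shifts of the argument, and contains all its values as constant maps.

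For $E\in\{C,Z\}$, $s\in A$ and $0\neq z\in Y_p$, put
$$E_s:=\{f(0)\mid f\in E,\ f(s)=0\}\quad\textrm{and}\quad U(E,z):=\langle s\in A\mid z\notin E_s\rangle.$$
Then $E_s=\{\Delta_sf(x)\mid f\in E\}$ for each $x$.

If $U(E,z)=A$ for every $z$, then all maps in $E$ have degree less than $n$. Indeed, suppose that the values of $f\in E$ generate a group of order $p^k>1$, and pick $z\neq0$ in this group. For $s$ in a generating set of $A$, the values of $\Delta_sf$ lie in a subgroup not containing $z$. By induction on $k$, every product of $k$ difference operators kills $f$.

Consider first $E=Z$. The values of the maps in $Z$ form a subgroup $W$, which is the $Z$-orbit of $0$. As $Z\unlhd G$, the group $K_\omega$ acts on $W$ by automorphisms, and $Z_{g(s)}=g(Z_s)$. Let $0\neq z\in W$. We have $s+Z_s\subseteq O$ for $s\in O$, while $O+z\neq O$. So $z\notin Z_s$ for some $s\in O$. By Lemma~\ref{density}, fewer than $|O|/(4n)$ elements $s\in O$ satisfy $z\in Z_s$. By Lemma~\ref{cut}, the others generate $A$. Thus $U(Z,z)=A$, and this is trivially true for $z\notin W$. So the maps in $Z$ have degree less than $n$.

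Now suppose that $U:=U(C,z)$ is proper, and note that $Y\leq U$. Let $\sigma$ add $z$ on $U$ and fix $A\setminus U$ pointwise. As $z\in C_s$ for $s\notin U$, the permutation $\sigma$ agrees on each pair of points with an element of $C$. So $\sigma\in P^{(2)}$, and $P^{(2)}=P$ because it is a normal $p$-subgroup of $G_i$. The elements of $P$ supported in $U$ therefore form a non-trivial normal subgroup of $P$, which contains a non-zero $f\in Z$. Choose $x$ with $f(x)\neq0$, and $s\notin U$. Then $x+ts\notin U$ for $1\leq t\leq n$, whence $\Delta_s^nf(x)=\pm f(x)\neq0$, a contradiction.
\end{proof}

\begin{lemma}\label{fitting}
We have $A\leq\Fit(G)$, and the weights of each $\Op_p(G)$ lie in $[-1,2n]$.
\end{lemma}
\begin{proof}
We prove by induction on $i$ that $Y_i\leq\Fit(G_i)$ and that, for every $p$, the group $\Op_p(G_i)$ is centralised by $A_{p'}$ and has its weights in $[-1,n+\log_p|(Y_i)_p|]$. Assume this for $i-1$, and let $Y_i/Y_{i-1}$ be a $p$-group. Let $R\unlhd G$ consist of the elements of $G_i$ that act on each coset of $Y_i/Y_{i-1}$ as a translation. Then $R$ contains $Y_i$ and $\Fit(G_i)$, and $R/G_{i-1}$ is an abelian $p$-group.

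Let $V$ be a chief factor of $GH$ inside $\Fit(G_{i-1})$, say a $q$-group. By induction $A_{q'}$ centralises $V$. For $a\in A_q$, the operator $y(a)$ shifts all weights one step in the same direction. Hence $([a]-1)^{2n+2}$ kills $V$. By Hall and Higman~\cite[Theorem~B]{HH}, an element of order $q$ in a soluble irreducible linear group over $\F_q$ has minimal polynomial of degree at least $q-1$. So $A$ centralises $V$.

Let $D\unlhd G$ be the centraliser in $R$ of all these chief factors. Then $\Fit(G_{i-1})$ is hypercentral in $D$. A soluble group with hypercentral Fitting subgroup is nilpotent, so $D\cap G_{i-1}=\Fit(G_{i-1})$. As $D/(D\cap G_{i-1})$ is abelian, $D$ is nilpotent. Therefore $Y_i\leq D\leq\Fit(G_i)$.

For $q\neq p$ we have $\Op_q(G_i)=\Op_q(G_{i-1})$. Put
$$P:=\Op_p(G_i),\quad P^-:=\Op_p(G_{i-1}),\quad N:=(Y_i)_pP^-,\quad w:=n+\log_p|(Y_{i-1})_p|.$$
Then $N\unlhd P$, its weights lie in $[-1,w]$, and $A_{p'}$ centralises it. Also $\mathbf C_P(N)\leq\mathbf C_P(Y_i)$. So, by Lemma~\ref{shear}, $\mathbf C_P(N)$ has its weights in $[-1,n-2]$ and is centralised by $A_{p'}$. Since $[P,A_{p'}]\leq\mathbf C_P(N)$, coprime action gives $[P,A_{p'}]=1$.

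Take a $\mu$-invariant series $N=N_0>N_1>\cdots$ that is central in $P$. The centraliser in $P$ of $N/N_j$, modulo that of $N/N_{j+1}$, embeds in $\Hom(N,N_j/N_{j+1})$. Thus the weights of $P/\mathbf C_P(N)$ are differences of weights of $N$, and all weights of $P$ lie in $[-w-1,w+1]$.

Finally, $P/P^-$ is a group of maps $A_p\to Y_i/Y_{i-1}$, closed under differences and under $\mu$. If it contained a map of degree greater than $w+2$, it would contain one of degree exactly $w+3$, and the weight $w+2$ would occur. As $2w+3<p-1$, this is impossible. So the weights of $P/P^-$, and hence those of $P$, lie in $[-1,w+1]$.
\end{proof}

\section{Step II: $\varphi$ is polynomial}\label{stepII}
\begin{lemma}\label{degree}
Let $A$ be an abelian $p$-group with $|A|\leq p^n$ and $p>(2n)^{25}$. Let $P\leq\Sym(A)$ be a $p$-group that contains the translations, is normalised by $\mu$, and has its weights in $[-1,2n]$. Then
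$$\sum_{i=0}^m(-1)^i\binom mi g^i(x)=0\quad\textrm{for all }g\in P\textrm{ and }x\in A.$$
Moreover, if $g$ lies in the stabiliser $P_0$, then so does $\partial g$.
\end{lemma}
\begin{proof}
Let $Q$ be a $\mu$-invariant subgroup of $P$ containing the translations, whose elements have degree at most $D$, where $2\leq D\leq6n^6$. Put $\ell:=nD(D+1)$, so that $2\ell D^2<p-1$. Let $M$ be the additive group of maps $A\to A$ generated by $Q$. The group $Q\mu$ acts on $M$ by $g^*f:=f\circ g$. Hence $M=M_0\oplus\cdots\oplus M_D$, where $M_j$ is homogeneous of degree $j$.

A $p$-group of automorphisms of $A$ centralises the factors of a composition series. Consequently,
\begin{itemize}
\item[$(\dagger)$] any product of $nD$ operators $g^*-1$, with the $g$ taken from a $p$-subgroup of $\Aut(A)$, kills all homogeneous maps of degree at most $D$.
\end{itemize}

\smallskip
\noindent\textit{Claim 1: $(g^*-1)^\ell M=0$ for $g\in Q$.}
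Let $h\in\mu$ have order greater than $D$. By the Schur--Zassenhaus theorem, $hg$ is $Q$-conjugate to $hg_0$ with $g_0\in\mathbf C_Q(h)$. Comparing homogeneous components shows that $g_0$ is linear. By $(\dagger)$,
$$\prod_{j=0}^D(g^*h^*-h^j)^{nD}=0\quad\textrm{on }M.$$
As $h^*$ is multiplication by $h^j$ on $M_j$, the left side is a polynomial in $h$ of degree at most $\ell D$, with coefficients in $\End(M)$. It vanishes at $p-1-D^2>\ell D$ or more points that are distinct modulo $p$. So it is zero, and we may put $h=1$.

\smallskip
\noindent\textit{Claim 2: the elements of $Q$ have degree at most $2n^2$.}
The map $g\mapsto\partial g$ is a homomorphism $Q_0\to\Aut(A)$. The group $Q_0$ preserves each $M_j\oplus\cdots\oplus M_D$, and acts on the successive quotients through this homomorphism. By $(\dagger)$, any product of $\ell$ operators $g^*-1$ with $g\in Q_0$ vanishes on $M$. Since $\ell<p$, the Lazard correspondence~\cite[Chapter~10]{Khukhro} shows that $\mathfrak q:=\{\log g^*\mid g\in Q_0\}$ is an additive group with the same weights as $Q_0$. For $X\in\mathfrak q$, the homogeneous components of $X(\mathrm{id})\in M$ thus have weights in $[-1,2n]$. So $X(\mathrm{id})$ has degree at most $2n+1$.

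Fix $g\in Q$, and let $g'(x)\in\Aut(A)$ be the linear part of the element $u\mapsto g(x+u)-g(x)$ of $Q_0$. For $v\in A$ and $t\in\Z$, define $\gamma_t\in Q_0$ by
$$\gamma_t(x):=g^{-1}(g(x)+tv)-g^{-1}(g(0)+tv).$$
Then $\gamma_t^*=1+tX+\cdots$ is a polynomial in $t$ of degree at most $D^2$. So $\log\gamma_t^*=tX+\cdots$ is a $\mathfrak q$-valued polynomial of degree at most $\ell D^2<p$, and $X\in\mathfrak q$. By the chain rule, $X(\mathrm{id})$ is the map $x\mapsto g'(x)^{-1}v-g'(0)^{-1}v$. Therefore $x\mapsto g'(x)^{-1}$ has degree at most $2n+1$. As $g'(x)$ is a $p$-element,
$$g'(x)=\sum_{i<n}\bigl(1-g'(x)^{-1}\bigr)^i.$$
Euler's identity $g'(x)x=\sum_jjg_j(x)$ now shows that $g$ has degree at most $(n-1)(2n+1)+1\leq2n^2$.

\smallskip
Choose $Q$ maximal for $D=2n^2$; in this case $\ell\leq m$. If $g\in\mathbf N_P(Q)$ and $v\in A$, then there is $b\in Q$ with $g(x+v)=b(g(x))$ for all $x$. Claim~1 applied to $b$ gives $\Delta_v^mg=0$. As $A$ has $n$ generators, $g$ has degree less than $nm=6n^6$. So Claim~2 applies to $\mathbf N_P(Q)$, and maximality gives $\mathbf N_P(Q)=Q$. Hence $Q=P$, and Claim~1 is the first assertion.

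For the second, $\mu$ acts trivially on the image of $\partial:P_0\to\Aut(A)$. By coprime action, this is also the image of $\mathbf C_{P_0}(\mu)$, on which $\partial$ is the identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
The hypotheses are symmetric in $A$ and $B$, so both lie in $\Fit(G)$ by Lemma~\ref{fitting}. Thus $\Omega=\prod_p\Omega_p$, where $P:=\Op_p(G)$ acts only on $\Omega_p$ and contains $A_p$ and $B_p$ as regular subgroups. Hence $\varphi=\prod_p\varphi_p$. The group $P$ is $2$-closed on $\Omega_p$, because its $2$-closure gives a normal $p$-subgroup of $G$.

Identify $\Omega_p$ with $B_p$. By Lemma~\ref{fitting} for $B$, we may apply Lemma~\ref{degree} to $P$. Taking $g=u\in A_p$ gives $\Delta_u^m\varphi_p=0$.

By Lemma~\ref{schur}, $\varphi_ph\varphi_p^{-1}\in P_0h$ for $h\in\mu$. The Schur--Zassenhaus theorem yields $g\in P_0$ with $\varphi_ph\varphi_p^{-1}=ghg^{-1}$ for all $h\in\mu$. So $g^{-1}\varphi_p$ commutes with $\mu$, and
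$$\partial\varphi_p=(\partial g)\,g^{-1}\varphi_p\in P_0\varphi_p.$$
As $G_\omega$ and $K_\omega$ have the same orbits, the last assertion follows.
\end{proof}

\section{Step III: linear parts are carry maps}\label{stepIII}
The following lemma, which involves no permutation groups, is the source of the integer parts in Theorem~\ref{thrm:main}.

\begin{lemma}\label{linear}
Let $A$ and $B$ be abelian $p$-groups of order at most $p^n$, let $m\geq2$ and let $p>2mn$. Let $f:A\to B$ be a map, and let $L_s$, for $s\in A$, be subgroups of $B$ with $\Delta_s^mf(x)\in L_s$ for all $x$. Then there is a carry map $\psi$ with $L_\psi(s)\leq L_s$ and $\psi(s)\in\partial f(s)+L_s$ for all $s\in A$.
\end{lemma}
\begin{proof}
We may take $L_0=0$. Fix an epimorphism $\pi:\Z^n\to A$, and put $B^\vee:=\Hom(B,\Q/\Z)$. Let $(u_j,\lambda_j)$, for $j\in J$, list the pairs in which $u_j$ runs through a transversal and a basis of $\ker\pi$, and $\lambda_j\in B^\vee$ vanishes on $L_{\pi(u_j)}$. Put $c_j:=\lambda_j(\partial f(\pi u_j))$. For $I\subseteq J$, set
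$$U_I:=\sum_{j\in I}\Z_pu_j\leq\Z_p^n\quad\textrm{and}\quad D_I:=B^\vee/\langle\lambda_j\mid j\in I\rangle.$$
Unmarked tensor products are over $\Z_p$.

\smallskip
\noindent\textit{The dual statement.}
Consider the pairs $(\xi,z)\in\Hom(\Z^n,\Q)\times B$ such that, for each $j$, either $\xi(u_j)\in\Z$ or $\lambda_j(z)=0$. Let $E\leq(\Q/\Z)^J$ be generated by the corresponding vectors $(\lfloor\xi(u_j)\rfloor\lambda_j(z))_j$.

It suffices to show that $(c_j)\in E$. Indeed, suppose that $(c_j)$ is the sum of the vectors of some pairs $(\xi_i,z_i)$ with $z_i\neq0$. As $\partial f(0)=0$, the indices with $u_j\in\ker\pi$ show that these pairs define a carry map $\psi$. The other indices give the two required properties.

By duality, we must show that $\sum_ja_jc_j=0$ whenever $(a_j)\in\Z^J$ annihilates $E$. For such a vector,
\begin{equation}\label{eq:syzygy}
\sum_{j\in I}a_j\lambda_j\otimes u_j=0\quad\textrm{in }D_{J\setminus I}\otimes U_I,\textrm{ for every }I\subseteq J.
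\end{equation}
This is because the characters of that group are generated by the maps $\lambda\otimes u\mapsto\xi(u)\lambda(z)$, where $\xi(u_j)\in\Z$ for $j\in I$ and $\lambda_j(z)=0$ for $j\notin I$.

Let $R$ be the completed group ring $\Z_p[[\Z_p^n]]$, which acts on maps $A\to B$ by shifting the argument. Put $y_j:=y(u_j)$ and $\rho:=\sum_ja_j\lambda_j\otimes y_j\in B^\vee\otimes R$. The functional $\lambda\otimes r\mapsto\lambda((rf)(0))$ sends $\rho$ to $\sum_ja_jc_j$. By hypothesis it kills each $\lambda_j\otimes y_j^mR$. So it is enough to prove that
\begin{equation}\label{eq:goal}
\rho\in\sum_{j\in J}\lambda_j\otimes y_j^mR.
\end{equation}

\smallskip
\noindent\textit{A complex on the cube.}
The pairs $(I,I')$ with $I\cup I'=J$ are the faces of a cube, the dimension of a face being $|I\cap I'|$. Let $W=(W_I)_{I\subseteq J}$ be a family of bounded chain complexes of $\Z_p$-modules, with compatible maps for the inclusions between subsets. Let $\T(W)$ be the total complex of cellular cochains of the cube, with coefficients $D_{I'}\otimes W_I$ on the face $(I,I')$. Thus $D_{I'}\otimes W_{I,i}$ has cohomological degree $|I\cap I'|-i$. We need two facts.

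\smallskip
(a) \textit{If every $W_I$ is torsion-free and $H_i(W_I)=0$ for $i\leq n$, then $H^0\T(W)=0$.}

For a quotient $D$ of $B^\vee$, let $C(D,I)$ be the complex with terms $D/\langle\lambda_j\mid j\in F\rangle$ in degree $|F|$, for $F\subseteq I$. Filtering $\T(W)$ by $|I|$, we obtain the complexes $C(D_{J\setminus I},I)\otimes W_I$ as graded pieces.

We claim that $H^iC(D,I)=0$ for $i\geq\log_p|D|$. This is clear for $I=\emptyset$. If $j\in I$, then $C(D,I)$ is the shifted cone of
$$C(D,I\setminus\{j\})\longrightarrow C(D/\langle\lambda_j\rangle,I\setminus\{j\}).$$
It is acyclic if $\lambda_j=0$ in $D$. Otherwise $D/\langle\lambda_j\rangle$ is smaller than $D$, and the claim follows by induction on $|I|$. Since $W_I$ is flat, each graded piece has cohomology only in negative degrees. This proves~(a).

\smallskip
(b) \textit{Let $\mathcal K_I$ be the Koszul complex of $(y_j^m)_{j\in I}$ over $R$. The constant $0$-cochains give an isomorphism}
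$$(B^\vee\otimes R)\Big/\sum_j\lambda_j\otimes y_j^mR\;\cong\;H^0\T(\mathcal K).$$

First replace $R$ by the polynomial ring $\Sigma:=\Z_p[x_j\mid j\in J]$, and $y_j^m$ by $x_j$. The Koszul complex then resolves the $\Z_p$-free module $\Sigma/(x_j\mid j\in I)$, and may be replaced by it. Consider the multidegree of a monomial with support $F$. It occurs on the faces with $I\cap F=\emptyset$, with coefficients $D_{I'}$. For $j\notin F$, the terms with $j\in I'\setminus I$ cancel those with $j\in I\cap I'$. There remains $D_F$ in degree $0$, represented by constant cochains.

So the complex over $\Sigma$ has cohomology $(B^\vee\otimes\Sigma)/\sum_j\lambda_j\otimes x_j\Sigma$ in degree $0$, and no other cohomology. Its terms are sums of modules $D\otimes\Sigma$. These have no higher Tor with $R$ over $\Sigma$, because $R$ is flat over $\Z_p$. Applying $-\otimes_\Sigma R$ gives~(b).

\smallskip
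\noindent\textit{The part of weight $1$.}
Inside $\mathcal K_I$, consider the Koszul complex of $(y_j^m)_{j\in I}$ over the subring $R_I:=\Z_p[[U_I]]$. Give its exterior generators weight $m$, so that the differential commutes with $\mu$. Let $W_I$ be its part of weight $1$. Then $W_{I,0}$ lies in the augmentation ideal $\mathfrak a$ of $R_I$. The isomorphism $\mathfrak a/\mathfrak a^2\cong U_I$ gives compatible chain maps $W_I\to U_I$, sending $y_j$ to $u_j$.

Choose $I_0\subseteq I$ such that $(u_j)_{j\in I_0}$ is a basis of $U_I$. Then $R_I$ is the power series ring in the $y_j$ with $j\in I_0$, and their $m$th powers form a regular sequence. Hence our Koszul complex is $\mu$-equivariantly quasi-isomorphic to that of $(y_j^m)_{j\in I\setminus I_0}$ over $R_I/(y_j^m\mid j\in I_0)$. The $i$th term of the latter has weights between $im$ and $im+n(m-1)$. For $1\leq i\leq n$ these lie in $[2,p-1]$, so the weight $1$ does not occur. For $i=0$, the part of weight $1$ is spanned by the $y_j$ with $j\in I_0$. Therefore $H_0(W_I)\cong U_I$, and $H_i(W_I)=0$ for $1\leq i\leq n$. So the kernels $W_I'$ of the surjections $W_I\to U_I$ satisfy the hypothesis of~(a).

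At the vertex $(I,J\setminus I)$, the constant cochain $\rho$ equals $\sum_{j\in I}a_j\lambda_j\otimes y_j$, since the other $\lambda_j$ vanish in $D_{J\setminus I}$. These elements define a $0$-cocycle of $\T(W)$. Its image in $\T(U)$ is zero by~\eqref{eq:syzygy}. As the $U_I$ are free, it is a cocycle of $\T(W')$, and so a coboundary by~(a). Hence $\rho$ is a coboundary in $\T(\mathcal K)$, and~(b) gives~\eqref{eq:goal}.
\end{proof}

\section{Step IV: the theorem and its corollaries}\label{stepIV}
\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Let $K$ be as in Reduction~\ref{reduction1}, and identify $\Omega$ with $A$. For $s\in A$, let $O_s$ be the $K_\omega$-orbit of $s$. As in the theory of Schur rings, we consider the section $U_s/R_s$, where
$$U_s:=\langle O_s\rangle\quad\textrm{and}\quad R_s:=\{z\in A\mid O_s+z=O_s\}.$$
The cosets of $U_s$ are the components of $\Cay(A,O_s)$. The cosets of $R_s$ are the classes of vertices with equal out-neighbourhoods. Both partitions are block systems of $K$, so $\varphi$ maps them to the cosets of subgroups $\varphi(U_s)$ and $L_s:=\varphi(R_s)$ of $B$.

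For each $x\in A$, the group induced by the stabiliser of $x+U_s$ on $(x+U_s)/R_s$ satisfies $(*)$ and has a reduced orbital digraph. It contains $U_s/R_s$ and $\varphi(U_s)/L_s$ as regular subgroups. For the base point $x+R_s$, the bijection between them is induced by $u\mapsto\varphi(x+u)-\varphi(x)$. Let $f_p:A_p\to B_p$ be the $p$-component of the restriction of $\varphi$ to $A_p$. As $s_p\in U_s$, Proposition~\ref{rigid} gives
$$\Delta_{s_p}^mf_p(x)\in L_s\ \textrm{ for }x\in A_p,\qquad\textrm{and}\qquad\sum_p\partial f_p(s_p)+L_s\subseteq\varphi(O_s).$$

Apply Lemma~\ref{linear} to $f_p$, attaching to $u\in A_p$ the subgroup $B_p\cap\bigcap_{s:\,s_p=u}L_s$. We obtain carry maps $\psi_p$, whose direct product $\psi$ satisfies
\begin{equation}\label{eq:final}
L_\psi(s)\leq L_s\quad\textrm{and}\quad\psi(s)+L_\psi(s)\subseteq\varphi(O_s)\quad\textrm{for every }s\in A.
\end{equation}
For $s\neq0$ we have $0\notin\varphi(O_s)$, so $\psi$ is injective by~\eqref{eq:carry}. For $s\in S$ we have $\varphi(O_s)\subseteq T$. As $|A|=|B|$ and $|S|=|T|$, the theorem follows.
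\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wreath}]
Take $\psi$ as in~\eqref{eq:final}, with all $z_i\neq0$. If every $\xi_i$ is integral, then $\psi$ is a group isomorphism. Otherwise $U:=\pi(\xi_i^{-1}(\Z))$ is a proper subgroup of $A$ for some $i$, and $z_i\in L_s$ for all $s\notin U$. So $Y:=\bigcap_{s\notin U}R_s$ contains $\varphi^{-1}(z_i)\neq0$. As $s\notin R_s$ for $s\neq0$, we have $Y\leq U$. Hence $s+Y\subseteq O_s\setminus U\subseteq S\setminus U$ for $s\in S\setminus U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dci}]
Consider matrices with at most $n^2+1$ rows and at most $n$ columns. Prescribing which minors vanish and which are invertible defines finitely many schemes of finite type over $\Z$. After finitely many primes are inverted, each is a finite union of smooth locally closed subschemes. By Hensel's lemma, we can choose $p_1(n)\geq p_0(n)$ with the following property. For $p>p_1(n)$, every such matrix over $\F_p$ lifts to $\Z_p$ in such a way that each set of rows keeps its rank.

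Let $\psi$ be a carry map from $\F_p^d$ to itself, where $d\leq n$ and $p>p_1(n)$. We claim that there is a linear map $\alpha$ with $\alpha(s)\in\psi(s)+L_\psi(s)$ for all $s$. We may suppose that $\pi$ is reduction modulo $p$. Then $\xi_i=\eta_i/p$ with $\eta_i$ integral, and $\sum_i\eta_i\otimes z_i=0$ in $\End(\F_p^d)$. A linear relation in this space is a sum of relations with at most $d^2+1$ terms. Splitting $\psi$ accordingly, we may assume that it has at most $d^2+1$ terms.

Changing the $\eta_i$ by multiples of $p$ changes $\psi$ by a linear map and does not change $L_\psi$. So we may assume that the $\eta_i$ agree modulo $p^2$ with a rank-preserving lift. Then each $s\in\F_p^d$ has a preimage $u$ such that $p^2\mid\eta_i(u)$ whenever $p\mid\eta_i(u)$. The corresponding terms of $\psi(s)$ vanish, and so $\psi(s)\in L_\psi(s)$. This proves the claim.

Apply the claim to each factor $\psi_p$ of the map in~\eqref{eq:final}, with $B=A$. We obtain an endomorphism $\alpha$ of $A$ with $\alpha(s)\in\varphi(O_s)$ for all $s$. It is injective and maps $S$ onto $T$.
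\end{proof}

\end{document}
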